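\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\rk{\operatorname{rk}}
\def\Tot{\operatorname{Tot}}
\def\Cotor{\operatorname{Cotor}}
\def\Rbar{\overline{R}}

\begin{document}

\title{The periods of finite complexes and the size of the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, at every prime and every height, a complex annihilated by a fixed power of $p$ has a $v_n$-self map whose period is at most linear in the length of the complex. This rate is best possible. We deduce that the average $p$-rank of the first $N$ stable homotopy groups of spheres grows faster than every power of $\log N$. We also show that, at odd primes, the divided beta elements $\beta_{sp^j/k}$ survive for all $k$ up to a fixed fraction of $p^j$.
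\end{abstract}

\maketitle

\section{Introduction}

A self map $w:\Sigma^dY\to Y$ of a finite complex can be iterated. If we include the bottom cell and project to the top cell, the iterates give a family of elements in the stable homotopy groups of spheres, one in every $d$ stems. The periodicity theorem of Hopkins and Smith \cite{HS} supplies such maps at all chromatic heights, but it gives no control of $d$. Our subject is the way $d$ depends on $Y$, since this decides how much the periodic families contribute to $\pi_\ast S^0$.

We first fix some notation. All spectra are localized at a prime $p$. We write $BP_\ast=\ZZ_{(p)}[v_1,v_2,\ldots]$, with $|v_n|=2p^n-2$. A finite spectrum has type $n$ if $K(n)$ is the first Morava $K$-theory which does not annihilate it. For a finitely generated $\ZZ_{(p)}$-module $A$, we write $\rk A$ for the least number of generators.

At height $2$ the period is known in several important cases. The Smith-Toda complex $V(1)=S^0/(p,v_1)$ has a $v_2$-self map of the least possible degree if $p\geq5$ \cite{Smith}, and it has a $v_2^9$-self map if $p=3$ \cite{BeP}. At $p=2$ there is the $v_2^{32}$-self map of \cite{BHHM}. These periods govern $K(2)$-local calculations. For example, Goerss and Henn \cite{GH} identify the Brown-Comenetz dual of the $K(2)$-local sphere at $p=3$ by a congruence modulo $144$, the period of $V(1)$. In \S 3.6 of that paper they recover the $K(2)$-local period from a table of homotopy groups. Results of this kind are obtained one complex at a time.

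For a family of complexes, algebra makes a prediction. The formula
\begin{equation}\label{right-unit}
\eta_R(v_n)\equiv v_n+v_{n-1}t_1^{p^{n-1}}-v_{n-1}^pt_1 \mod (p,\ldots,v_{n-2}),\qquad n\geq 2,
\end{equation}
shows that $v_2^{p^j}$ is invariant modulo $(p,v_1^k)$ exactly when $k\leq p^j$. So one expects $S^0/(p,v_1^k)$ to have a period of the order of $k$. The methods of Oka \cite{Oka} construct $v_2^{p^j}$, for $p\geq 5$, when $k$ is at most a constant multiple of $2^j$. Our first result shows that algebra predicts the correct order, at all heights and primes.

Say that $Y$ has \emph{length at most $L$ over $F$} if $Y$ is a retract of a spectrum with a filtration of length $L$ whose quotients have the form $F\wedge Z$. Thus $S^0/(p,v_1^k)$ has length at most $k$ over $V(1)$.

\begin{thm}\label{main-period}
Let $F$ be a finite spectrum of type $n\geq1$. There is an integer $c$ with the following property. Suppose that $Y$ has length at most $L$ over $F$ and that $p^a$ annihilates the identity of $Y$. If $p^j\geq p^{a+c}L$, then there is a map
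$$
w:\Sigma^{p^j|v_n|}Y\longrightarrow Y
$$
which induces multiplication by $v_n^{p^j}$ in $BP$-homology.
\end{thm}

For $n\geq2$ the linear dependence on $L$ cannot be improved; see Remark \ref{sharp}. The first application is to the Adams-Novikov $2$-line.

\begin{cor}\label{beta}
Let $p$ be odd. There is an integer $c$ so that, for all $s\geq1$ and $1\leq k\leq p^{j-c}$, the class $\beta_{sp^j/k}$ is a permanent cycle and detects a non-zero element of $\pi_\ast S^0$.
\end{cor}

The difference between $2^j$ and $p^j$ is significant. The elements $\beta_{sp^j/k}$ with fixed $j$ and $k$ occur with density proportional to $p^{-j}$. If $k$ is bounded by $2^j$, the densities have a finite sum. If $k$ may run up to $p^{j-c}$, every $j$ contributes the same amount, and the average rank of the first $N$ stems is at least of the order of $\log N$. Our main result gains one further logarithm from each further height.

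\begin{thm}\label{main-growth}
Let $p$ be any prime and let $r\geq1$. There is a constant $\epsilon>0$ so that, for all sufficiently large $N$,
$$
\frac1N\sum_{k=1}^N\rk\pi_kS^0\ \geq\ \epsilon\,(\log N)^r .
$$
\end{thm}

The best earlier lower bound known to us has $\log\log N$ on the right hand side. It was announced by Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski as a consequence of the disproof of the telescope conjecture \cite{BHLS}. We make no use of that disproof. In the other direction, Burklund \cite{BuBig} bounds the rank above by $\exp(O((\log N)^3))$. We do not obtain polynomial growth, and we have no estimate for the dependence of $\epsilon$ on $r$, because our constants come from the nilpotence theorem.

By Kervaire and Milnor \cite{KM}, the $p$-rank of the group $\Theta_k$ of homotopy $k$-spheres is at least $\rk\pi_kS^0-2$ for $k\geq5$. Hence Theorem \ref{main-growth} also holds with $(\Theta_k)_{(p)}$ in place of $\pi_kS^0$.

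The key step is a homotopical form of the fact that $\binom{p^{i+a}}{r}$ is divisible by $p^a$ for $0<r\leq p^i$. In Theorem \ref{binomial} we show that, in any filtered $\EE_2$-ring, the $p^{i+a}$th power of an even class in the associated graded ring lifts, modulo $p^a$, through $p^i$ stages of the filtration. The universal example is a filtered form of the path fibration over $\Omega S^{d+1}$, and the relevant piece of it turns out to have only two cells. This use of the double loop space of a sphere is inspired by Mahowald's construction of $\eta_j$ \cite{Mah}, and by the role of the James filtration in the proof of the nilpotence theorem \cite{DHS}. We apply the result to the descent filtration of one of Burklund's multiplicative Moore spectra \cite{BuMoore}.

Theorem \ref{main-period} and Corollary \ref{beta} are proved in Section 4. In Section 5 we estimate the length of the cofiber of a self map, which lets us pass from one height to the next. Theorem \ref{main-growth} is proved in Section 6.

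\section{Background}

We work in the $\infty$-category of $p$-local spectra and use the theory of $\EE_k$-algebras from \cite{HA}. The spectrum $BP$ is an $\EE_2$-ring \cite{BM}. We write $DY$ for the Spanier-Whitehead dual of $Y$, and $Y/w$ for the cofiber of a self map $w$. We will use without comment that if $p^a$ annihilates the identity of $Y$, then $p^{2a}$ annihilates the identity of $Y/w$.

\subsection{Exponents}
Let $R$ be a ring spectrum and let $\Rbar\to S^0$ be the fiber of its unit. Following \cite{MNN}, define $e_R(Y)$ to be the least $L$ so that the natural map
$$
\Rbar^{\wedge L}\wedge Y\longrightarrow Y
$$
is null. Thus $e_R(Y)\leq L$ if and only if $Y\to(S^0/\Rbar^{\wedge L})\wedge Y$ has a retraction.

\begin{lem}\label{exponent}
\begin{enumerate}
\item The number $e_R(Y)$ does not increase on passing to a retract or on smashing with another spectrum. The exponent of a finite wedge is the maximum of the exponents of the summands.
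\item If $X\to Y\to Z$ is a cofiber sequence, then $e_R(Y)\leq e_R(X)+e_R(Z)$.
\item If $Y$ is finite, then $e_R(DY)=e_R(Y)$.
\item If $R$ is finite of type $n$, then $e_R(Y)<\infty$ for every finite $Y$ of type at least $n$.
\item Let $w$ be a self map of $Y$ with $R\wedge w=0$. If $e_R(Z)\leq l$, then $g\circ w^l=0$ for every map $g:Y\to Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), if $e_R(Z)\leq L$ then $\Rbar^{\wedge L}\wedge Y\to Y$ factors through $X$, and by naturality a further $e_R(X)$ factors of $\Rbar$ annihilate it. For (3), both of the maps in question are adjoint to $\Rbar^{\wedge L}\to S^0\to Y\wedge DY$. Part (4) follows from (1), (2), the inequality $e_R(R)\leq1$, and the thick subcategory theorem \cite{HS}. In (5) the map $w$ factors through $\Rbar\wedge Y\to Y$. So $w^l$ factors through $\Rbar^{\wedge l}\wedge Y\to Y$, and $g\circ w^l$ factors through $\Rbar^{\wedge l}\wedge Z\to Z$.
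\end{proof}

\subsection{Finite ring spectra with a periodicity}
The following result collects what we need from the theory of periodicity.

\begin{prop}\label{base}
Let $n\geq1$. There is a finite $\EE_3$-ring $R$ of type $n$, a power $b$ of $p$, and an element $x\in\pi_dR$, $d=b|v_n|$, so that
\begin{enumerate}
\item $x\wedge1=1\wedge x$ in $\pi_d(R\wedge R)$;
\item $v_n^b\wedge1=1\wedge x$ in $\pi_d(BP\wedge R)$.
\end{enumerate}
Given a finite $\EE_2$-ring $R'$ of type greater than $n$, we may also arrange that
\begin{enumerate}
\item[(3)] $1\wedge x=0$ in $\pi_d(R'\wedge R)$.
\end{enumerate}
These properties persist if $x$ is replaced by $x^p$. The cofiber $R/x$ has type greater than $n$.
\end{prop}

\begin{proof}
Burklund \cite{BuMoore} shows that for all $n$ and $k$ there is a generalized Moore spectrum of type $n$ with the structure of an $\EE_k$-ring. Let $R$ be one of these, with $k=3$. By the periodicity theorem (\cite{HS}; see also \cite[\S 4]{HoSt}), $R$ has a self map which induces $v_n^b$ in $K(n)$-homology, for some power $b$ of $p$, and zero in $K(h)$-homology for all other $h\leq\infty$. Let $x$ be its restriction to the unit.

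In each of (1), (2) and (3), the difference of the two sides has trivial Hurewicz image in every Morava $K$-theory. It is therefore nilpotent, by the nilpotence theorem \cite{HS}. The three homotopy rings are graded commutative and are annihilated by a power of $p$. So the equations hold once $x$ is replaced by $x^{p^i}$ for large $i$. Finally, $x$ acts invertibly on $K(n)_\ast R$.
\end{proof}

\subsection{Filtered rings}\label{filtered}
A \emph{graded filtered spectrum} $A$ is a collection of towers
$$
\cdots\longrightarrow A_m^{s+1}\longrightarrow A_m^s\longrightarrow\cdots,\qquad s\in\ZZ,
$$
one for each $m\geq0$. We call $m$ the weight and $s$ the filtration. These objects form a symmetric monoidal $\infty$-category under Day convolution. Let $S^k(m,s)$ be the object which is concentrated in weight $m$, is $S^k$ in filtrations at most $s$, and is zero in higher filtrations. A map $S^k(m,s)\to A$ is the same thing as a map $S^k\to A_m^s$. Passing to the colimit of each tower is a symmetric monoidal functor to graded spectra, which we call forgetting the filtration.

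We need only one kind of example. Let $X^\bullet$ be a cosimplicial $\EE_2$-ring and fix integers $d$ and $L\geq 1$. The Whitehead tower is a lax symmetric monoidal functor, so
\begin{equation}\label{decalage}
A_m^s=\Tot_L\big(\tau_{\geq dm+s}X^\bullet\big)
\end{equation}
is an $\EE_2$-algebra in graded filtered spectra, naturally in $X^\bullet$. The spectrum $A^s_m$ is $(dm+s-L)$-connective.

An $\EE_3$-ring $R$ is an associative algebra in $\EE_2$-rings, so its Amitsur complex $R^{\wedge\bullet+1}$ is a cosimplicial $\EE_2$-ring. For every spectrum $E$ we have
\begin{equation}\label{tot}
\Tot_L(E\wedge R^{\wedge\bullet+1})\simeq E\wedge\big(S^0/\Rbar^{\wedge(L+1)}\big);
\end{equation}
see \cite[\S 2]{MNN}.

\section{Powers in a filtered $\EE_2$-ring}

In this section we fix an even integer $d\geq2$ and integers $i\geq0$ and $a\geq1$. We put
$$
L=p^i,\qquad m=p^{i+a},\qquad C=S^{dm-1}\cup_{p^a}e^{dm},
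$$
and we write $q:C\to S^{dm}$ for the pinch map.

\begin{thm}\label{binomial}
To each $\EE_2$-algebra $A$ in graded filtered spectra and each $x\in\pi_d(A_1^0/A_1^1)$ one can assign a homotopy class
$$
\phi(x):C\longrightarrow A_m^0/A_m^{L+1}
$$
with the following properties.
\begin{enumerate}
\item It is natural for maps of $\EE_2$-algebras.
\item Its projection to $A_m^0/A_m^1$ is $x^m\circ q$.
\item If $x$ is the image of $v\in\pi_dA_1^0$, then $\phi(x)$ is the image of $v^m\circ q$.
\end{enumerate}
\end{thm}

\subsection{The universal example}
Let $B$ be the free $\EE_2$-algebra on a generator $y:S^{d-1}(1,1)\to B$. Its part of weight $k$ is a finite spectrum $B_k$ placed in filtration $k$, and $B_0=S^0$. Let
$$
\tau y:S^{d-1}(1,0)\longrightarrow S^{d-1}(1,1)\longrightarrow B
$$
be the same class regarded in filtration $0$. The $\infty$-category of left $B$-modules is monoidal. Let $P$ be the free associative algebra in this $\infty$-category on the pointed module $B\to B/\tau y$. It has the James filtration $B=P^{(0)}\to P^{(1)}\to\cdots$ by $B$-modules, with
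$$
P^{(l)}/P^{(l-1)}\simeq B\wedge S^{dl}(l,0).
$$
In weight $m$ this quotient is $\Sigma^{dl}B_{m-l}$, placed in filtration $m-l$. So in weight $m$ the James filtration and the given filtration agree up to reindexing. To be precise, for $0\leq s\leq L$ we have
\begin{equation}\label{two-filtrations}
P_m^s/P_m^{L+1}\simeq\big(P^{(m-s)}/P^{(m-L-1)}\big)_m,
\end{equation}
where on the right we have forgotten the filtration. The graded algebra $P^0/P^1$ is the free associative algebra on $S^d$. In particular $P_m^0/P_m^1\simeq S^{dm}$.

A map $x:S^d\to A_1^0/A_1^1$ is the same thing as a map $S^{d-1}\to A_1^1$ together with a null-homotopy of its image in $A_1^0$. The first of these determines a map of $\EE_2$-algebras $B\to A$, which makes $A$ an associative algebra in $B$-modules. The null-homotopy then determines a map of associative algebras
\begin{equation}\label{classifying}
P\longrightarrow A
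\end{equation}
which carries the generator of $P_1^0/P_1^1$ to $x$. This construction is natural in $A$ and takes homotopies of $x$ to homotopies.

\subsection{The homology of the universal example}
In this subsection we forget filtrations and regard $B$ and $P$ as graded spectra. Let $\Lambda$ be $\FF_p$ or $\ZZ/p^a$.

The bar construction $S^0\wedge_BS^0$ on a free $\EE_2$-algebra is the free associative algebra on the suspension of the generator \cite[\S 5.2.2]{HA}. This is the stable form of the equivalence $B\Omega^2S^{d+1}\simeq\Omega S^{d+1}$. Hence
$$
H_\ast(S^0\wedge_BS^0;\Lambda)=\Lambda[t]
$$
is the Hopf algebra on a primitive class $t$ of degree $d$ and weight $1$.

The augmentation $B\to S^0$ sends $y$ to zero, so it extends to a map of algebras $P\to S^0$. The functor $S^0\wedge_B(-)$ is monoidal, so $S^0\wedge_BP$ is the free associative algebra on $S^d$. The map of algebras
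$$
S^0\wedge_BP\longrightarrow S^0\wedge_BS^0
$$
is an equivalence in weight $1$, and hence an equivalence. It identifies the homology of $S^0\wedge_BP^{(l)}$ with the subcomodule $\Lambda[t]_{\leq l}$ of polynomials of degree at most $l$.

For a graded $B$-module $N$, descent along $H\Lambda\wedge B\to H\Lambda$ gives a natural spectral sequence
$$
\Cotor_{\Lambda[t]}\big(\Lambda,H_\ast(S^0\wedge_BN;\Lambda)\big)\Longrightarrow H_\ast(N;\Lambda).
$$
It converges, and is finite in each weight, because the augmentation ideal of $B$ has positive weight. If $N=P^{(l)}/P^{(l')}$, then the part of weight $m$ of the cobar complex lies entirely in internal degree $dm$, and the spectral sequence collapses. With (\ref{two-filtrations}) we obtain isomorphisms
\begin{equation}\label{cotor}
H_{dm-r}(P_m^s/P_m^{L+1};\Lambda)\cong
\Cotor^r_{\Lambda[t]}\big(\Lambda,\ \Lambda[t]_{\leq m-s}/\Lambda[t]_{\leq m-L-1}\big)_m .
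\end{equation}
The subscript on the right denotes the part of weight $m$.

\begin{lem}\label{two-cells}
The spectrum $Q=P_m^1/P_m^{L+1}$ is equivalent to $S^{dm-1}$. The boundary map $S^{dm}\simeq P_m^0/P_m^1\to\Sigma Q$ has degree divisible by $p^a$.
\end{lem}

\begin{proof}
First take $\Lambda=\FF_p$ and $s=1$. The comodule in (\ref{cotor}) has the basis $t^{m-L+r}$, $0\leq r<L$. Since $m-L$ is divisible by $L=p^i$, the element $t^{m-L}$ is a polynomial in the primitive class $t^L$. So its coproduct is $1\otimes t^{m-L}$ plus terms whose right hand factor has degree at most $m-2L$. It follows that multiplication by $t^{m-L}$ is an isomorphism from the subcomodule
$$
U=\FF_p[t]_{\leq L-1}\subseteq\FF_p[t]
$$
onto our comodule, raising weight by $m-L$.

Multiplication gives an isomorphism of coalgebras $U\otimes\FF_p[t^L]\cong\FF_p[t]$. By the K\"unneth theorem,
$$
\Cotor_{\FF_p[t]}(\FF_p,U)\cong\Cotor_{\FF_p[t^L]}(\FF_p,\FF_p).
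$$
We need the part of weight $L$. It is one-dimensional, spanned by the class $[t^L]$ in cohomological degree $1$. Thus the finite $p$-local spectrum $Q$ has the mod $p$ homology of $S^{dm-1}$, and the first statement follows.

Now take $\Lambda=\ZZ/p^a$ and $s=0$. The coefficients $\binom mr$ are divisible by $p^a$ for $1\leq r\leq L$. Hence $t^m$ is primitive in $\Lambda[t]_{\leq m}/\Lambda[t]_{\leq m-L-1}$. By (\ref{cotor}) and naturality, the projection $P_m^0/P_m^{L+1}\to S^{dm}$ is onto in homology with coefficients in $\ZZ/p^a$. So the boundary map is zero with these coefficients.
\end{proof}

\begin{proof}[Proof of Theorem \ref{binomial}]
By Lemma \ref{two-cells}, the map $q:C\to S^{dm}$ lifts to $P_m^0/P_m^{L+1}$. Fix such a lift once and for all, and define $\phi(x)$ to be its composite with the map induced by (\ref{classifying}). Property (1) is clear, and (2) holds because (\ref{classifying}) is multiplicative.

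In the situation of (3), we may represent $x$ by the zero map $S^{d-1}\to A_1^1$ with the null-homotopy given by $v$. Then $B\to A$ factors through the augmentation. So $P\to A$ factors through $S^0\wedge_BP$, which is the free associative algebra on $S^d(1,0)$, and the generator is sent to $v$. In weight $m$ this free algebra is $S^{dm}(m,0)$. Hence $P_m^0/P_m^{L+1}\to A_m^0/A_m^{L+1}$ is the projection to $S^{dm}$ followed by $v^m$.
\end{proof}

\section{The construction of the self maps}

Let $R$ and $x\in\pi_dR$ be as in Proposition \ref{base}. The next result is a more precise form of Theorem \ref{main-period}. It describes the self map after smashing with any ring over which $x$ is already defined.

\begin{thm}\label{self-map}
Let $L$ be a power of $p$, let $a\geq1$, and put $m=p^aL$. Suppose that $e_R(Y)\leq L$ and that $p^a$ annihilates the identity of $Y$. Then there is a map $w:\Sigma^{dm}Y\to Y$ with the following property. If $E$ is an $\EE_2$-ring and $v\in\pi_dE$ satisfies $v\wedge1=1\wedge x$ in $\pi_d(E\wedge R)$, then
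$$
E\wedge w=v^m\wedge Y
$$
as maps of left $E$-modules $\Sigma^{dm}E\wedge Y\to E\wedge Y$.
\end{thm}

\begin{proof}
For an $\EE_2$-ring $E$, let $A(E)$ be the filtered ring (\ref{decalage}) made from $X^\bullet=E\wedge R^{\wedge\bullet+1}$. Put $T=S^0/\Rbar^{\wedge(L+1)}$. By (\ref{tot}) there are natural maps $A(E)_m^0\to E\wedge T$.

The group $\pi_d(A(E)_1^0/A(E)_1^1)$ is the equalizer of the two maps
$$
\pi_d(E\wedge R)\rightrightarrows\pi_d(E\wedge R\wedge R).
$$
By Proposition \ref{base}(1) it contains $1\wedge x$, so Theorem \ref{binomial} provides a class $\phi(1\wedge x)$. The spectrum $A(E)_m^{L+1}$ is $(dm+1)$-connective and $C$ has dimension $dm$. Therefore $\phi(1\wedge x)$ lifts uniquely to $A(E)_m^0$. Let
$$
f_E:C\longrightarrow E\wedge T
$$
be the resulting map, and write $f:C\to T$ for the case $E=S^0$. By naturality and uniqueness, $f_E$ is the composite of $f$ with the unit of $E$.

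Suppose that $v\in\pi_dE$ is as in the statement. The coaugmentation $\tau_{\geq d}E\to A(E)_1^0$ takes $v$ to a lift of $1\wedge x$. So Theorem \ref{binomial}(3) gives
\begin{equation}\label{over-E}
f_E=(v^m\wedge1)\circ q.
\end{equation}

Since $p^a$ annihilates the identity of $Y$, the map $q\wedge Y$ has a section $\sigma$. Since $e_R(Y)\leq L$, the map $Y\to T\wedge Y$ has a retraction $\rho$. Define $w$ to be the composite
$$
\Sigma^{dm}Y\xrightarrow{\ \sigma\ }C\wedge Y\xrightarrow{\ f\wedge Y\ }T\wedge Y\xrightarrow{\ \rho\ }Y.
$$
By (\ref{over-E}), the composite of $w$ with the unit $Y\to E\wedge Y$ is $v^m\wedge Y$. A map of $E$-modules out of $E\wedge Y$ is determined by its restriction to $Y$, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-period}]
We may assume that $a\geq1$. By Lemma \ref{exponent}, the number $e=e_R(F)$ is finite and $e_R(Y)\leq eL$. Choose $c$ so that $p^c\geq pbe$, and choose a power $L'$ of $p$ with $eL\leq L'\leq peL$. If $p^j\geq p^{a+c}L$, then $p^j=bp^{a'}L'$ with $a'\geq a$. Now apply Theorem \ref{self-map} with $L'$ and $a'$, and take $E=BP$ and $v=v_n^b$.
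\end{proof}

\begin{proof}[Proof of Corollary \ref{beta}]
The complex $Y=S^0/(p,v_1^k)$ has length at most $k$ over $V(1)$, and $p^2$ annihilates its identity. By Theorem \ref{main-period} there is a constant $c\geq1$ so that $Y$ has a self map $w$ inducing $v_2^{p^j}$ whenever $k\leq p^{j-c}$. By the geometric boundary theorem \cite[\S 2.3]{Rav}, the composite of $w^s$ with the inclusion of the bottom cell and the projection to the top cell is detected by $\beta_{sp^j/k}$. This class is non-zero in the $E_2$-term \cite{MRW}. It has filtration $2$, so it cannot be the target of a differential.
\end{proof}

\begin{rem}\label{sharp}
Let $n\geq2$ and take $R$, $x$ and $b$ from Proposition \ref{base} at height $n-1$, with $R$ a generalized Moore spectrum. The complexes $R/x^L$ have length at most $L$ over the type $n$ complex $R/x$, and they are all annihilated by one power of $p$. The comodule $BP_\ast(R/x^L)$ has $BP_\ast/(p,\ldots,v_{n-2},v_{n-1}^{bL})$ as a quotient. By (\ref{right-unit}), a self map can induce $v_n^{p^j}$ only if $p^j\geq bL$. Thus the dependence on $L$ in Theorem \ref{main-period} is optimal.
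\end{rem}

\section{The exponent of a cofiber}

To repeat the construction at the next height we need the exponent of $Y/w^l$. The obvious estimate multiplies the exponent of $Y$ by $l$, and this is too weak for our purposes. The point of the following result is that the two numbers may be added instead.

\begin{prop}\label{cofiber}
Let $R$ and $x$ be as in Proposition \ref{base}, and let $R'$ be a finite ring spectrum of type $n+1$. Suppose that $e_R(Y)\leq L$ and that $w:\Sigma^{dm}Y\to Y$ satisfies $R\wedge w=x^m\wedge Y$. Then for all $l\geq1$,
$$
e_{R'}(Y/w^l)\leq(2L+l)\cdot m\cdot e_{R'}(R/x).
$$
\end{prop}

\begin{proof}
We have $R\wedge Y/w\simeq(R/x^m)\wedge Y$, and $R/x^m$ has a filtration of length $m$ whose quotients are suspensions of $R/x$. By Lemma \ref{exponent},
\begin{equation}\label{one-layer}
e_{R'}(R\wedge Y/w)\leq m\cdot e_{R'}(R/x).
\end{equation}

The spectrum $Y/w^l$ is the cofiber of a map between two suspensions of $Y$, so $e_R(Y/w^l)\leq2L$. It is therefore a retract of
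$$
\big(S^0/\Rbar^{\wedge2L}\big)\wedge Y/w^l .
$$
The first factor has a filtration of length $2L$ with quotients $\Rbar^{\wedge k}\wedge R$. The second has a filtration of length $l$ whose quotients are suspensions of $Y/w$. The smash product of these filtrations has length $2L+l-1$. Each of its quotients is a finite wedge of suspensions of spectra $\Rbar^{\wedge k}\wedge R\wedge Y/w$. The result follows from (\ref{one-layer}) and Lemma \ref{exponent}.
\end{proof}

We now fix the constants for the rest of the paper. Let $n\geq2$ and put $a=4^n$. For $1\leq i\leq n$, choose a ring $R_i$ of type $i$ and an element $x_i$ as in Proposition \ref{base}. For $i<n$ we require condition (3) of that proposition with $R'=R_n$. After raising the $x_i$ to suitable powers, we may assume that $b$ is the same for all $i$. Write $e_i$ for $e_{R_i}$, and put $\mu=bp^a$. Finally, let $\gamma$ be a power of $p$ which is at least as large as each of the numbers
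$$
\mu,\qquad e_1(S^0/p),\qquad e_1(S^0/p^{2^n}),\qquad 3p^a\,e_{i+1}(R_i/x_i)\quad(1\leq i<n).
$$
These numbers are finite by Lemma \ref{exponent}(4). The constants $\mu$ and $\gamma$ depend only on $p$ and $n$.

\begin{cor}\label{step}
Let $1\leq i\leq n$ and let $L$ be a power of $p$. Suppose that $e_i(Y)\leq L$ and that $p^a$ annihilates the identity of $Y$. Then $Y$ has a self map $w$ so that
\begin{enumerate}
\item $BP\wedge w$ is multiplication by $v_i^{\mu L}$;
\item if $i<n$, then $R_n\wedge w=0$;
\item if $i<n$ and $l\geq L$, then $e_{i+1}(Y/w^l)\leq\gamma Ll$.
\end{enumerate}
\end{cor}

\begin{proof}
Take the map $w$ of Theorem \ref{self-map}, with $m=p^aL$. For (1) use $(E,v)=(BP,v_i^b)$, and for (2) use $(E,v)=(R_n,0)$. The choice $(E,v)=(R_i,x_i)$ shows that Proposition \ref{cofiber} applies. This gives (3), since $2L+l\leq3l$.
\end{proof}

\section{The rank of the stable stems}

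We prove Theorem \ref{main-growth} with $r=n-1$. We construct many generalized Moore spectra of type $n$, each with a periodic family. We then map all of them to a single complex with $2^n$ cells, and show that the resulting homotopy classes are independent.

Let $N$ be large. Let $J$ be the greatest integer with $p^{6^nJ}\leq N/2$, and put $G=p^{3^nJ}$. Thus $J$ is asymptotic to a positive constant times $\log N$, and $G^{2^n}\leq N/2$. We assume that $N$ is so large that
$$
p^J\geq\gamma(p\gamma)^{n-1}\qquad\text{and}\qquad G\geq2n|v_n|.
$$

\subsection{Many Moore spectra}
Choose integers $j_1,\ldots,j_{n-1}$ with
$$
3^iJ\leq j_i<(3^i+1)J.
$$
Define $L_1=\gamma$ and $L_{i+1}=\gamma p^{j_i+1}L_i$, so that
\begin{equation}\label{Li}
L_i=\gamma(p\gamma)^{i-1}p^{j_1+\cdots+j_{i-1}}.
\end{equation}
Since $j_1+\cdots+j_{i-1}\leq(3^i-1)J$, we have $L_i\leq p^{3^iJ}$. In particular $L_i\leq p^{j_i}$ for $i<n$, and $L_n\leq G$.

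Next choose integers $l_1,\ldots,l_n$ with
$$
p^{j_i}<l_i\leq p^{j_i+1}\quad(i<n),\qquad 0\leq l_n\leq\frac{N}{2|v_n|\mu L_n},
$$
and put $c_i=\mu L_il_i$. We call the sequences $(c_1,\ldots,c_n)$ which arise in this way \emph{admissible}.

\begin{lem}\label{count}
The number of admissible sequences is at least
$$
\frac{N\,J^{n-1}}{2|v_n|\,\mu\,\gamma(p\gamma)^{n-1}} .
$$
\end{lem}

\begin{proof}
The sequence $(c_i)$ determines all of the choices. Indeed $L_1$ is fixed, so $c_1$ determines $l_1$, hence $j_1$ and $L_2$. Then $c_2$ determines $l_2$, and so on.

There are $J^{n-1}$ choices of $(j_i)$. For each of them there are at least $p^{j_i}$ choices of $l_i$ for $i<n$, and at least $N/(2|v_n|\mu L_n)$ choices of $l_n$. By (\ref{Li}), the powers $p^{j_i}$ cancel in the product.
\end{proof}

\begin{prop}\label{moore}
For each admissible sequence there is a finite spectrum $Y$ of type $n$ with the following properties.
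\begin{enumerate}
\item It is obtained from $S^0/p$ by taking successive cofibers of self maps which become multiplication by $v_1^{c_1},\ldots,v_{n-1}^{c_{n-1}}$ after smashing with $BP$.
\item We have $e_n(Y)\leq G$, and $p^{2^n}$ annihilates the identity of $Y$.
\item There is a class in $\pi_\ast Y$ with Hurewicz image
$$
v_n^{c_n}\in BP_\ast Y=BP_\ast/(p,v_1^{c_1},\ldots,v_{n-1}^{c_{n-1}}).
$$
\end{enumerate}
\end{prop}

\begin{proof}
We construct spectra $Y_i$ with $e_i(Y_i)\leq L_i$ whose identity is annihilated by $p^{2^i}$. Begin with $Y_1=S^0/p$. Given $Y_i$, let $w_i$ be the self map provided by Corollary \ref{step} with $L=L_i$. For $i<n$ put $Y_{i+1}=Y_i/w_i^{l_i}$. Since $l_i\geq L_i$, we have
$$
e_{i+1}(Y_{i+1})\leq\gamma L_il_i\leq L_{i+1}.
$$
Take $Y=Y_n$. The class in (3) is the restriction of $w_n^{l_n}$ to the bottom cell.
\end{proof}

\subsection{A common target}
The next complex is much larger than any of the $Y$, but its dimension is still polynomial in $G$.

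\begin{prop}\label{target}
There is a finite spectrum $M$ of type $n$, with $2^n$ cells in dimensions between $0$ and $N/2$, and a map $\iota:S^0\to M$, with the following property. If $e_n(Z)\leq G$ and $p^{2^n}$ annihilates the identity of $Z$, then every map $S^0\to Z$ extends over $\iota$.
\end{prop}

\begin{proof}
Put $H_i=G^{2^i-1}$, so that $H_{i+1}=GH_i^2$. We construct spectra $M_i$ with $e_i(M_i)\leq H_i$ whose identity is annihilated by $p^{2^{n+i}}$. Note that $2^{n+i}\leq a$ for $i\leq n$. Begin with $M_1=S^0/p^{2^n}$. Given $M_i$ with $i<n$, let $u_i$ be the self map provided by Corollary \ref{step} with $L=H_i$, and put $M_{i+1}=M_i/u_i^{H_i}$. Then
$$
e_{i+1}(M_{i+1})\leq\gamma H_i^2\leq H_{i+1}.
$$
Let $M=M_n$, and let $\iota$ be the inclusion of the bottom cell. The dimension of $M$ is
$$
n+\sum_{i<n}\mu H_i^2|v_i|\ \leq\ 2n|v_n|H_n\ \leq\ G^{2^n}\ \leq\ N/2.
$$

A map $S^0\to Z$ extends over $M_1$, by the hypothesis on the identity of $Z$. Suppose that it has been extended to $g:M_i\to Z$, with $i<n$. We have $R_n\wedge u_i=0$ and $H_i\geq G\geq e_n(Z)$. So $g\circ u_i^{H_i}=0$ by Lemma \ref{exponent}(5), and $g$ extends over $M_{i+1}$.
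\end{proof}

\subsection{The proof of the main theorem}
Let $\mathfrak a=(p,v_1,\ldots,v_{n-1})$, and let $\Gamma\to BP$ be the local cohomology spectrum of $BP$ at $\mathfrak a$ \cite{GM}. Then
$$
\pi_\ast\Gamma\cong\Sigma^{-n}BP_\ast/(p^\infty,v_1^\infty,\ldots,v_{n-1}^\infty).
$$
Every map of $BP$-modules to $BP$ from a module with $\mathfrak a$-power torsion homotopy lifts uniquely to $\Gamma$. Hence a finite spectrum $X$ of type $n$, together with a map $X\to S^0$, determines a homomorphism
$$
\lambda_X:\pi_\ast X\longrightarrow BP_\ast X\longrightarrow\pi_\ast\Gamma .
$$
This homomorphism is natural for maps over $S^0$.

\begin{proof}[Proof of Theorem \ref{main-growth}]
Fix an admissible sequence and let $Y$ be as in Proposition \ref{moore}. Let $h$ be the dimension of its top cell, and put $X=\Sigma^{-h}Y$, with its projection $X\to S^0$ to the top cell.

By Proposition \ref{moore}(1), the module $BP\wedge Y$ is the Koszul module on the sequence $p,v_1^{c_1},\ldots,v_{n-1}^{c_{n-1}}$, and the projection is the standard one. Since $\Gamma$ is the colimit of the desuspended Koszul modules, the map $BP_\ast X\to\pi_\ast\Gamma$ sends the generator to a unit multiple of $1/(pv_1^{c_1}\cdots v_{n-1}^{c_{n-1}})$. So Proposition \ref{moore}(3) gives a class in $\pi_\ast X$ whose image under $\lambda_X$ is a unit multiple of
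\begin{equation}\label{fraction}
\frac{v_n^{c_n}}{p\,v_1^{c_1}\cdots v_{n-1}^{c_{n-1}}} .
\end{equation}
The degree of this class is $c_n|v_n|-h\leq N/2$.

By Proposition \ref{moore}(2) and Lemma \ref{exponent}(3), the spectrum $DX$ satisfies the hypotheses of Proposition \ref{target}. So the map $S^0\to DX$ dual to the projection extends over $M$. Dually, the projection factors as
$$
X\longrightarrow DM\xrightarrow{\ D\iota\ }S^0 .
$$
By naturality, the fraction (\ref{fraction}) lies in the image of $\lambda_{DM}$.

Distinct admissible sequences give distinct fractions. These fractions have order $p$ and are linearly independent over $\FF_p$. The rank of a finitely generated $\ZZ_{(p)}$-module does not increase on passing to a submodule or a quotient. Therefore $\sum_{k\leq N/2}\rk\pi_kDM$ is at least the number of admissible sequences.

On the other hand, $DM$ has $2^n$ cells, in dimensions between $-N/2$ and $0$. Rank is subadditive in exact sequences, so
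$$
\sum_{k\leq N/2}\rk\pi_kDM\ \leq\ 2^n\sum_{k=0}^N\rk\pi_kS^0 .
$$
Combining these inequalities with Lemma \ref{count}, we obtain
$$
\frac1N\sum_{k=0}^N\rk\pi_kS^0\ \geq\ \frac{J^{n-1}}{2^{n+1}|v_n|\,\mu\,\gamma(p\gamma)^{n-1}} .
$$
The denominator does not depend on $N$, and $J$ is asymptotic to a positive constant times $\log N$. Since $n\geq2$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
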